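\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Fock}{\mathcal F}
\newcommand{\Lie}{\mathcal{L}ie}
\newcommand{\br}{\{\;,\,\}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
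\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{defnalpha}{Definition}
\renewcommand{\thedefnalpha}{\Alph{defnalpha}}

\begin{document}

\title[Compatible brackets and commuting quantum Hamiltonians]{Compatible brackets and commuting quantum Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two compatible Poisson brackets determine a family of commuting Hamiltonians. We prove that these Hamiltonians have commuting quantizations in the formal neighbourhood of any point where the pencil attains its maximal rank and its finitely many degenerate members are modelled on Lie algebras. These Lie algebras are arbitrary, the brackets need not be linear, and the Hamiltonians may be singular at the point. In particular the result applies to every pair of compatible Lie brackets, to nonlinear pencils with reductive isotropy of the expected rank, and to the traces of the powers of a recursion operator.
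\end{abstract}

\maketitle

\section*{Introduction}

Let $\br_\bullet$ and $\br_\circ$ be Poisson brackets such that $\br_t:=\br_\bullet+t\br_\circ$ is Poisson for every $t$. Suppose that $F$ is a Casimir function of $\br_a$ and $G$ is one of $\br_b$, where $a\neq b$. The expression $\{F,G\}_t$ has degree at most one in $t$ and vanishes at $a$ and at $b$, so
\[
\{F,G\}_\bullet=\{F,G\}_\circ=0 .
\]
Thus a pair of compatible brackets, a \emph{pencil}, comes with commuting Hamiltonians. This mechanism, and its counterpart for two symplectic structures, goes back to F.~Magri \cite{Mag}. It is the main reason for studying compatible structures.

The algebra behind it is well understood. In \cite{Str1}, H.~Strohmayer proved that the operad $\Lie^2$ of two compatible Lie brackets, studied by V.~Dotsenko and A.~Khoroshkin \cite{DK}, is Koszul, and in \cite{Str2} he described pencils by means of a prop. Much less is known about quantization. Each bracket $\br_t$ has a star product \cite{Kon}, but this product is not linear in $t$, and nothing remains of the calculation above. In this paper we ask whether its conclusion remains true.

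\begin{defnalpha}
Let $\K[[x]]$ be a power series algebra with a Poisson bracket, and let $A$ be a deformation quantization of it over $\K[[\hbar]]$. A subset of $\K[[x]]$ is \emph{quantizable in $A$} if it is contained in the reduction modulo $\hbar$ of a commutative subalgebra of $A$.
\end{defnalpha}

Commuting functions on a symplectic manifold with independent differentials are part of a system of Darboux coordinates, and are therefore locally quantizable. The local problem lies at the critical points. There M.~Garay and D.~van Straten \cite{GvS} found an infinite sequence of obstructions, which they called anomalies. A.~Odesskii and V.~Rubtsov remarked in \cite{OR} that no general way of quantizing Magri's scheme is known. The known positive results concern particular pencils, for which they give polynomial lifts. For the argument shift pencil this was done for reductive Lie algebras by L.~Rybnikov \cite{Ryb} and by B.~Feigin, E.~Frenkel and V.~Toledano Laredo \cite{FFT}, and for certain centralizers by T.~Arakawa and A.~Premet \cite{AP}. For other pairs of compatible Lie brackets the question is posed in \cite[Problem 3]{PY}.

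We prove a general local result, Theorem \ref{main}. Consider a point at which some member of the pencil has the largest rank occurring in the pencil. Only finitely many members have smaller rank there, and, as in the work of A.~Bolsinov and A.~Izosimov \cite{BI}, it is these that govern the singularity. Suppose that near each of them the pencil is linearizable, or more generally of \emph{Lie type}, by a change of coordinates which may depend on $t$. We show that then \emph{all Hamiltonians of the pencil are simultaneously quantizable, to all orders in $\hbar$}. The hypothesis is automatically satisfied by any two compatible Lie brackets. For nonlinear pencils there is a sufficient condition which can be read off from the $1$-jets of the brackets.

The proof places a vacuum module at each degenerate member and glues these modules over the projective line of the parameter $t$. The gluing follows the treatment of the Gaudin and Hitchin systems in \cite{FFR,BD}. A nonlinear pencil has no global Lie algebra, so we glue along free fields that quantize Darboux coordinates. This requires a description of the centre at the critical level, near a regular point, for an arbitrary family of Lie algebras. We obtain it from a version of the Wakimoto realization \cite[Ch.~5--6]{Fre} in which the Borel subalgebra is replaced by a polarization that moves with the point. For simple Lie algebras, isomorphisms between localized vacuum modules and Wakimoto modules appear in the work of R.~Fedorov \cite{Fed}.

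In Section \ref{section1} we define the Hamiltonians of a pencil and families of Lie type. In Section \ref{section2} we construct the free field realization and compute the centre. In Section \ref{section3} we carry out the gluing and apply the result to several classes of compatible brackets.

The ground field $\K$ is algebraically closed of characteristic zero. We write $\Res$ for the coefficient of $z^{-1}$ in a Laurent series in $z$.

\section{Pencils of Poisson brackets}
\label{section1}

\subsection{Families of brackets}

Let $R$ be a commutative $\K$-algebra and let $R[[x]]=R[[x^1,\dotsc,x^n]]$. By \emph{coordinates} we mean $n$ series without constant term whose Jacobian matrix is invertible. We let $\eps=(\eps^{ij})$ denote the standard symplectic matrix of size $2d$, bordered by zeros to the size required.

\begin{defn}
A \emph{family} over $R$ is a continuous $R$-bilinear Poisson bracket on $R[[x]]$. Its \emph{constant matrix} is $(\{x^i,x^j\}|_{x=0})$. A family is \emph{regular of rank $2d$} if all minors of $(\{x^i,x^j\})$ of size greater than $2d$ vanish and the constant matrix is congruent over $R$ to $\eps$. It is \emph{affine} if in some coordinates $e_1,\dotsc,e_n$ we have
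\[
\{e_i,e_j\}=\sum_k c_{ij}^ke_k+\omega_{ij},\qquad c_{ij}^k,\ \omega_{ij}\in R .
\]
\end{defn}

An affine family with chosen coordinates amounts to a Lie algebra $\g$ over $R$ with basis $e_i$ and a $2$-cocycle $\omega$. We denote it by $(\g,\omega)$. If $R$ is local and the minors vanish, a family is regular as soon as its constant matrix has rank $2d$ over the residue field.

The splitting theorem of \cite{Wei} holds over $R$.

\begin{prop}
\label{darboux}
If the constant matrix is congruent to a block sum whose first block is the standard symplectic matrix of size $2d$, then there are coordinates $y^1,\dotsc,y^{2d},c^1,\dotsc,c^{r}$ with $\{y^i,y^j\}=\eps^{ij}$, $\{y^i,c^j\}=0$ and $\{c^i,c^j\}\in R[[c]]$. If the family is regular of rank $2d$, then $\{c^i,c^j\}=0$.
\end{prop}

\begin{proof}
Let $p,q$ be two of the coordinates, with $\{p,q\}|_{x=0}=1$. Solving successively modulo powers of $q$, we multiply $q$ by a unit so that $\{p,q\}=1$. The derivations $H_p=\{p,\cdot\}$ and $H_q=\{q,\cdot\}$ then commute. Replace every other coordinate $f$ by $\sum_{i,j}(-q)^ip^jH_p^iH_q^jf/i!j!$, which commutes with $p$ and $q$. By the Jacobi identity the brackets of the new coordinates do not involve $p$ and $q$, and we continue by induction. The last claim follows from the vanishing of the minors.
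\end{proof}

In the regular case we call $w=(y,c)$ \emph{Darboux coordinates}. Thus $\{w^i,w^j\}=\eps^{ij}$, and the Casimirs form the subalgebra $R[[c]]$.

\subsection{The Hamiltonians of a pencil}

Let $\br_t=\br_\bullet+t\br_\circ$ be a pencil on $\K[[x]]$. For $a\in\Pone$ the \emph{local family} at $a$ is the family over $\K[[z]]$ given by
\[
\br^a:=\br_{a+z}\quad(a\neq\infty,\ z=t-a),\qquad
\br^\infty:=\br_\circ+z\br_\bullet\quad(z=1/t).
\]

\begin{defn}
The pencil is \emph{regular} of rank $2d$ if it is so as a family over $\K(t)$. In that case a point $a\in\Pone$ is called \emph{degenerate} if the member $\br^a|_{z=0}$ has rank less than $2d$ at the origin. A \emph{Hamiltonian} of the pencil is a coefficient, with respect to $z$, of a Casimir $F\in\K((z))[[x]]$ of some local family. The closed subalgebra $\Mcal\subset\K[[x]]$ generated by the Hamiltonians is the \emph{Magri algebra}.
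\end{defn}

Regularity says that some member attains at the origin the largest rank occurring in the pencil. There are then finitely many degenerate points. At any other point the local family is regular over $\K[[z]]$, hence affine by Proposition \ref{darboux}.

The Magri algebra contains the Casimirs of all nondegenerate members. It also contains every Lenard chain, i.e.~every sequence $f_0,f_1,\dotsc$ with $\{f_0,\cdot\}_\bullet=0$ and $\{f_{m+1},\cdot\}_\bullet=-\{f_m,\cdot\}_\circ$, because $\sum f_mt^m$ is a Casimir.

\begin{prop}
\label{generators}
Let $(y,c)$ be Darboux coordinates over $\K(t)$ for a regular pencil. Then $\Mcal$ is topologically generated by the Laurent coefficients of $c^1,\dotsc,c^r$ at $\infty$.
\end{prop}

\begin{proof}
We work modulo a power of the ideal $(x)$. A Casimir of the local family at $a$ is then a polynomial in the $c^j$ with coefficients in $\K((z))$. Hence its coefficients are polynomials in the Laurent coefficients of the $c^j$ at $a$. Write $c^j=\sum_l\phi_l(t)f_l(x)$ with finitely many $\K$-linearly independent $\phi_l\in\K(t)$. The Laurent coefficients of $c^j$ at any point span the same space as the $f_l$.
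\end{proof}

\subsection{Families of Lie type}

\begin{defn}
\label{lietype}
A family on $\K[[z]][[x]]$ is of \emph{Lie type} if there is an affine family over $\K[[z]]$ which is regular over $\K((z))$ and has coordinates $(x,u)$ over $\K[[z]]$ such that
\[
\{x^i,u^l\}=0,\qquad \{u^l,u^m\}\in\K,
\]
and such that the given brackets $\{x^i,x^j\}$ are obtained from it by setting $u=0$.
\end{defn}

The coordinates $(x,u)$ need not be those in which the family is affine, and the list $u$ may be empty. So a local family of a regular pencil which is affine is of Lie type. The definition also allows us to pass to a transversal of a symplectic leaf, and to a smooth level set of Casimirs.

\begin{ex}
Let $\fl$ be a semisimple Lie algebra, $S\subset\fl^*$ a Slodowy slice, and $\chi\colon S\to\mathbb A^{\rk\fl}$ the map given by the basic invariants. Consider a smooth formal subscheme of $S\times\mathbb A^m$ over $\K[[z]]$ cut out transversally by equations $\chi(\xi)=\phi(z,c)$. Choose as origin a section along which $\xi$ is generically a regular element. This family is of Lie type: the $u^l$ are Darboux coordinates along the orbit together with the components of $\chi-\phi$. The subregular slices give in this way unfoldings of Kleinian singularities.
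\end{ex}

Recall that the \emph{isotropy Lie algebra} of a Poisson bracket on $\K[[x]]$ is the kernel of its constant matrix, with the bracket given by the linear terms.

\begin{prop}
\label{reductive}
Consider a regular pencil of rank $2d$ in $n$ variables. If the isotropy Lie algebra of the member at $a$ is reductive of rank $n-2d$, then the local family at $a$ is affine.
\end{prop}

\begin{proof}
By Proposition \ref{darboux} we may split off a symplectic factor and assume that the constant matrix vanishes at $z=0$. Write the isotropy algebra as $\fs\oplus\fz$, with $\fs$ semisimple and $\fz$ the centre. Regard the family as a single Poisson bracket on $\K[[z,x]]$. It vanishes at the origin, and its linear part is a central extension of $\fs\oplus\fz$ by $\K z$. The Levi factor $\fs$ acts trivially on the radical of this extension.

The formal Levi decomposition theorem of A.~Wade \cite{Wad} says that a formal Poisson bracket vanishing at the origin has coordinates $s_i,r_j$, corresponding to a Levi factor and the radical of its linear part, in which $\{s_i,s_j\}$ and $\{s_i,r_j\}$ are linear. Here $\{s_i,r_j\}=0$, and we may take $z$ as one of the $r_j$. The corank of the family is thus $\rk\fs+\dim\fz$ minus the rank of the matrix $(\{r_i,r_j\})$. The hypothesis forces $\{r_i,r_j\}=0$. Subtracting from the remaining coordinates their values at $x=0$, we obtain affine coordinates over $\K[[z]]$.
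\end{proof}

\begin{prop}
\label{extend}
In the situation of Definition \ref{lietype}, let $w$ be Darboux coordinates of the given family over $\K((z))$. Then the affine family has coordinates $(\tilde w,u)$ over $\K((z))$ with $\{\tilde w^i,\tilde w^j\}=\eps^{ij}$, $\{\tilde w^i,u^l\}=0$ and $\tilde w|_{u=0}=w$.
\end{prop}

\begin{proof}
After a linear change we have $u=(u',u'')$, where the $u'$ are symplectic coordinates and the $u''$ are Casimirs. The brackets $\{x^i,x^j\}$ do not involve $u'$, and they form a regular family over $\K((z))[[u'']]$. Let $w'$ be Darboux coordinates for it. Then $w=\Psi(w'|_{u=0})$ for an automorphism $\Psi$ of the constant bracket $\eps$, and we put $\tilde w=\Psi(w')$.
\end{proof}

\section{Vacuum modules and free fields}
\label{section2}

\subsection{Vacuum modules}
\label{vacuum}

Let $(\g,\omega)$ be an affine family over $R[[z]]$. Put $L=\g[z^{-1}]$, a Lie algebra over $R$ with the subalgebra $\g$. Writing $\ad a$ for the matrix in the basis $e_i$, we define the \emph{critical cocycle}
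\[
\kappa(a,b):=\tfrac12\Res\tr\bigl(\ad a\cdot\partial_z(\ad b)\bigr).
\]
For a constant Lie algebra this is the usual critical level. Let $U$ be the $R[\hbar]$-algebra generated by the $R$-module $L$ with the relations
\begin{equation}
\label{relations}
ab-ba=\hbar[a,b]+\hbar\Res\omega(a,b)+\hbar^2\kappa(a,b).
\end{equation}
Both cocycles vanish on $\g$. By the Poincar\'e--Birkhoff--Witt theorem, $U/U\g$ has an $R[\hbar]$-basis of ordered monomials in the elements $e_{i,m}:=z^{-m-1}e_i$, $m\geq0$.

Give the elements of $L$ weight $1$ and $\hbar$ weight $2$. Every term on the right of \eqref{relations} has weight at least $2$. So the monomials of weight at least $m$ span a submodule, and these submodules form a decreasing filtration which each element of $L$ raises by one.

\begin{defn}
The \emph{vacuum module} $V=V(\g,\omega)$ is the completion of $U/U\g$ with respect to this filtration $V_{\geq m}$.
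\end{defn}

The module $V$ is $\hbar$-adically complete and has no $\hbar$-torsion. The quotient $J:=V/\hbar V$ is the polynomial ring in the $e_{i,m}$, completed by degree. We view it as the ring of functions on arcs. For $f\in R((z))[[e]]$ we write $f(z)$ for the result of substituting $e_i\mapsto\sum_{m\geq0}e_{i,m}z^m$, a series in $z$ with coefficients in $J$. If $x$ is any system of coordinates over $R[[z]]$, then the coefficients $x^i_m$ of the $x^i(z)$ are again free topological generators of $J$.

\subsection{Balanced polarizations}

Let $k\supset\K$ be an algebraically closed field and $\fl$ a finite dimensional Lie algebra over $k$. A solvable subalgebra $\p$ is called \emph{balanced} if
\[
\det(1+\ad a\,|\,\p)=\det(1-\ad a\,|\,\fl/\p)\qquad\text{for all }a\in\p .
\]
Equivalently, the nonzero weights of $\p$ on $\p$ are the negatives of those on $\fl/\p$, counted with multiplicity. The next result refines the existence of solvable polarizations, and its proof follows the classical induction, cf.~\cite[\S1.12]{Dix}.

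\begin{prop}
\label{balanced}
Let $\omega$ be a $2$-cocycle on $\fl$, and let $2d$ be the largest rank of the forms $\omega_\xi:=\omega+\xi([\;,\,])$, $\xi\in\fl^*$. For every $\xi$ there is a balanced solvable subalgebra of codimension $d$ which is isotropic for $\omega_\xi$.
\end{prop}

\begin{proof}
The conditions on the pair $(\xi,\p)$ are closed and the Grassmannian is complete. It is therefore enough to treat a dense set of $\xi$. We use induction on $\dim\fl$. If $\fl$ is semisimple or zero we may assume $\omega=0$. For regular semisimple $\xi$ we then take a Borel subalgebra containing the stabilizer of $\xi$.

Otherwise let $\fa$ be a minimal nonzero abelian ideal. Choose $\xi$ such that $\beta:=\omega_\xi$ and the map $\fa\to\fl^*$, $a\mapsto\beta(a,\cdot)$, both have maximal rank. The cocycle identity shows that $\fc:=\fa^\perp$ is a subalgebra and that $\beta|_\fa$ is $\fl$-invariant. So $\beta|_\fa$ is either nondegenerate or zero. Let $\beta'$ be the cocycle induced on $\fl':=\fc/(\fc\cap\fa)$. Then $\rk\beta-\rk\beta'$ equals $\dim\fa$ in the first case and $2\dim\fl/\fc$ in the second. Adding to $\xi$ a form that vanishes on $\fa$ leaves $\fc$ unchanged and alters $\beta'$ by an arbitrary coboundary. Hence $\beta'$ has maximal rank in its class. Let $\p'\subset\fl'$ be the subalgebra provided by induction.

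If $\beta|_\fa$ is nondegenerate, then $\fl=\fc\ltimes\fa$. By Lie's theorem $\fa$ has a $\p'$-stable Lagrangian subspace $\fb$. The subalgebra $\p=\p'\ltimes\fb$ is solvable and isotropic of codimension $d$. It is balanced because $\fa/\fb\cong\fb^*$.

If $\beta|_\fa=0$, let $\p$ be the preimage of $\p'$ in $\fc$. Again $\p$ is solvable and isotropic of codimension $d$. Put $\fa_0=\fa\cap\ker\beta$. The form $\beta$ gives a perfect $\fc$-invariant pairing of $\fl/\fc$ with $\fa/\fa_0$, so it remains to see that $[\fa_0,\fc]=0$. The map $\fa\to\fl^*$ has maximal rank. Hence its derivative in any direction $\zeta\in\fl^*$, which is $a\mapsto\zeta([a,\cdot])$, sends its kernel $\fa_0$ into its image, the annihilator of $\fc$. Thus $\zeta([\fa_0,\fc])=0$ for all $\zeta$.
\end{proof}

\subsection{A free field realization}
\label{wakimoto}

Let $(\g,\omega)$ be an affine family over $k[[z]]$. Let $\omega_0=\omega|_{z=0}$ have rank $2d$, and put $r=n-2d$. Choose linear forms $\sigma_1,\dotsc,\sigma_r$ on $\g$, constant in the basis $e_i$, whose restrictions to $\ker\omega_0$ form a basis of its dual. Put
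\[
B=k[[z,s^1,\dotsc,s^r]],\qquad \g_B=\g\otimes_{k[[z]]}B,\qquad s=\sum_j s^j\sigma_j\colon\g_B\to B .
\]

\begin{defn}
A \emph{moving polarization} is a $B$-subalgebra $\p\subset\g_B$, spanned by the first $n-d$ elements of a basis of $\g_B$, with the following properties.
\begin{enumerate}
\item The form $\omega+s([\;,\,])$ vanishes on $\p$.
\item The action of $\p$ on $\g_B$ is upper triangular in this basis.
\item The nonzero diagonal entries on $\p$, viewed as linear forms $\p\to B$, are the negatives of those on $\g_B/\p$, counted with multiplicity.
\end{enumerate}
\end{defn}

\begin{prop}
\label{freefield}
Suppose that a moving polarization exists. Then for every Casimir $f\in k[[z]][[e]]$, each coefficient of $f(z)$ lifts to a vector of $V(\g,\omega)$ annihilated by $\g$.
\end{prop}

\begin{proof}
\emph{Step 1: the classical realization.} Let $\tilde\g=\g_B\oplus B\mathbf c$ be the central extension defined by $\omega$, and let $\tilde\p=\p\oplus B\mathbf c$. Setting $s(\mathbf c)=1$ makes $s$ a character of $\tilde\p$. Let $f_1,\dotsc,f_d$ be the last $d$ basis elements. Put
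\[
C=B[[\gamma^1,\dotsc,\gamma^d]],\qquad X=\sum_i\gamma^if_i,\qquad\Theta=\bigoplus_iC\,\partial/\partial\gamma^i .
\]
The automorphism $\Phi=\exp(\ad X)$ of the Lie algebra $\Theta\ltimes\tilde\g_C$ is given by
\[
\Phi(v+a)=v-\eta(v)+e^{\ad X}a,\qquad \eta(v)=\frac{e^{\ad X}-1}{\ad X}\,v(X).
\]
The map $\Theta\to\tilde\g_C/\tilde\p_C$ induced by $\eta$ is an isomorphism, since it is one at $\gamma=0$. So for $a\in\tilde\g$ there are unique $v_a\in\Theta$ and $\theta_a\in\tilde\p_C$ with
\[
\Phi(v_a+a)=v_a+\theta_a .
\]
We have $[v_a+a,v_b+b]=[v_a,v_b]+[a,b]$. By uniqueness, $a\mapsto v_a+\theta_a$ is therefore a homomorphism of Lie algebras, and $v_{\mathbf c}=0$, $\theta_{\mathbf c}=\mathbf c$. For $a\in\g$ put $h_a=s(\theta_a)\in C$. Then, with brackets taken in $\g$,
\begin{equation}
\label{cocycle}
[v_a,v_b]=v_{[a,b]},\qquad v_a(h_b)-v_b(h_a)=h_{[a,b]}+\omega(a,b).
\end{equation}

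Introduce variables $\beta_i$ with $\{\beta_i,\gamma^j\}=\delta_i^j$, and let the $s^j$ be Casimirs. Put $m_a=\sum_iv_a^i\beta_i+h_a$, where $v_a=\sum_i v_a^i\,\partial/\partial\gamma^i$. These series vanish at $s=\gamma=\beta=0$, and by \eqref{cocycle} the substitution $e_i\mapsto m_{e_i}$ is a Poisson map
\[
m\colon k[[z]][[e]]\to k[[z]][[s,\gamma,\beta]] .
\]
We compute linear parts at $z=0$. Let $\p_0$ be the reduction of $\p$ modulo $(z,s)$. It is maximal isotropic for $\omega_0$ and so contains $\ker\omega_0$. For $a\in\p_0$ the linear part of $m_a$ is $s(a)+\omega_0(X,a)$, and these forms span the linear forms in $s$ and $\gamma$. If $a$ is the reduction of $f_i$, the linear part is $\beta_i$ plus a form in $s$ and $\gamma$. Hence $m$ is an isomorphism, and it identifies the Casimirs with $B$.

\emph{Step 2: the anomaly.} Extend $v$ and $h$ to $L$ by $k((z))$-linearity. Let $\Omega^1$ be the free $C[z^{-1}]$-module on $dz$, $ds^j$, $d\gamma^i$. The Lie algebra $L$ acts on it by Lie derivatives along the $v_a$. For a $k$-linear map $\nu\colon L\to\Omega^1$ put
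\[
\delta\nu(a,b)=v_a\nu(b)-v_b\nu(a)-\nu([a,b]).
\]
For two maps $L\times L\to\Omega^1$ we write $\tau\sim\tau'$ if $\tau-\tau'$ equals $\delta\nu$ up to exact forms, for some $\nu$ such that $\nu(\g)$ has no poles in $z$.

Let $A$ be a $k[[z]]$-linear map from $\g$ to square matrices over $C$ such that $a\mapsto v_a+A_a$ is a representation. Extend it to $L$ and put $\tau_A(a,b)=\tr(A_a\,dA_b)$. We claim that
\begin{equation}
\label{gauge}
\tau_{A'}\sim\tau_A\quad\text{if}\quad v_a+A'_a=g(v_a+A_a)g^{-1}\quad\text{with $g$ invertible over $C$.}
\end{equation}
A matrix $g$ with entries in $k$ does not change $\tau_A$, so we may assume $g\equiv1$ modulo the maximal ideal of $C$. The path $g_\rho=1+\rho(g-1)$ is invertible over $k[\rho][[z,s,\gamma]]$. Let $A$ now denote the transform by $g_\rho$, let a dot denote $d/d\rho$, and put $\phi=\dot g_\rho g_\rho^{-1}$. Then $\dot A_a=-v_a(\phi)+[\phi,A_a]$. Put $\nu(a)=\tr(\phi\,dA_a)$. Using $A_{[a,b]}=v_a(A_b)-v_b(A_a)+[A_a,A_b]$ we find
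\[
\delta\nu(a,b)=-\tr(\dot A_a\,dA_b)+\tr(\dot A_b\,dA_a)=-\dot\tau_A(a,b)+d\tr(A_a\dot A_b).
\]
Integrating over $0\leq\rho\leq1$ proves \eqref{gauge}.

We apply this twice. First, $e^{\ad X}$ intertwines the representations $v_a+\ad a$ and $v_a+\ad\theta_a$ on $\g_C$. Secondly, $v_a$ acts on $\Theta$ by the bracket, with matrix $D_a=-(\partial v_a^i/\partial\gamma^j)$. Applying $\Phi$ to the identity $[v_a+a,v]=[v_a,v]$ shows that $\eta$ intertwines this action with $v_a+\ad\theta_a$ on $\g_C/\p_C$.

In the triangular basis the form $\tau$ for $\ad\theta$ is the sum of $\alpha(\theta_a)\,d\alpha(\theta_b)$ over the diagonal entries $\alpha$. By property (3), the sum for $\g_C$ is twice the sum for $\g_C/\p_C$. Hence there is a map $\nu$, without poles on $\g$, such that modulo exact forms
\begin{equation}
\label{anomaly}
\tau_D(a,b)+\delta\nu(a,b)\equiv\tfrac12\tr(\ad a\cdot d\ad b).
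\end{equation}

\emph{Step 3: the Fock space.} Let $\Fock$ be the polynomial ring over $k[\hbar]$ in variables $s^j_m$, $\gamma^i_m$, $\beta_{i,m}$, $m\geq0$, of weight one, completed by weight. For $m\geq0$ define operators $\beta_{i,-m-1}=\hbar\,\partial/\partial\gamma^i_m$ and $\gamma^i_{-m-1}=-\hbar\,\partial/\partial\beta_{i,m}$. Form the fields
\[
s^j(z)=\sum_{m\geq0}s^j_mz^m,\qquad\gamma^i(z)=\sum_{m\in\Z}\gamma^i_mz^m,\qquad\beta_i(z)=\sum_{m\in\Z}\beta_{i,m}z^m .
\]
All their coefficients raise the weight by one. So they can be substituted in any $f\in C[z^{-1}]$, and modulo any given weight $f(z)$ is a polynomial in the fields with coefficients in $k((z))$.

For $f\,dg\in\Omega^1$ put $\oint f\,dg=\Res f(z)\partial_zg(z)$. These operators commute with each other, and exact forms give zero. Let $\hat v_a=\Res\sum_i{:}v_a^i(z)\beta_i(z){:}$. We have $\beta_i(z)\gamma^j(z')\sim\hbar\delta_i^j/(z-z')$, so Wick's theorem \cite[\S3.3]{Kac} gives
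\[
[\hat v_a,\textstyle\oint\alpha]=\hbar\oint v_a(\alpha),\qquad
[\hat v_a,\hat v_b]=\hbar\,\hat v_{[a,b]}+\hbar^2\oint\tau_D(a,b).
\]
The last term comes from the double contraction $-\hbar^2\tr(D_a(z)D_b(z'))/(z-z')^2$. By \eqref{cocycle} and \eqref{anomaly} the operators
\[
\hat a:=\hat v_a+\textstyle\oint h_a\,dz+\hbar\oint\nu(a),\qquad a\in L,
\]
satisfy the relations \eqref{relations}, and they raise the weight. For $a\in\g$ none of $v_a$, $h_a$, $\nu(a)$ has a pole, so $\hat a\cdot1=0$.

We obtain a $U$-linear map $V\to\Fock$. Modulo $\hbar$ the operator $\hat a$ is multiplication by $\Res m_a(z)$. So the reduction of our map is the isomorphism induced by $m$ on arcs, and hence $V\cong\Fock$. Multiplication by the $s^j_m$ commutes with all $\hat a$. Therefore every series in the $s^j_m$ is annihilated by $\g$. By Step 1, the coefficients of $f(z)$ correspond to such series.
\end{proof}

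\subsection{The centre at a regular point}

Now let $R$ be a commutative $\K$-algebra with a derivation $\partial$, and let $(\g,\omega)$ be an affine family over $R$. The homomorphism $e^{z\partial}\colon R\to R[[z]]$ turns it into a family over $R[[z]]$, whose vacuum module we denote by $V_R$.

The fields $e^{z\partial}\phi$, for $\phi\in R$, and $\sum_{m\in\Z}e_{i,m}z^m$ are mutually local on $U/U\g$. The derivation $\partial-\partial_z$ of $L$ preserves the bracket and both cocycles, and gives a translation operator, again denoted $\partial$. By the existence theorem \cite[Theorem 4.5]{Kac}, $U/U\g$ is a vertex algebra in which $R[\hbar]$ is central, and \eqref{relations} becomes
\begin{equation}
\label{ope}
[e_i{}_\lambda e_j]=\hbar\{e_i,e_j\}-\tfrac12\hbar^2\tr\bigl(((\lambda+\partial)\ad e_i)\cdot\ad e_j\bigr).
\end{equation}
It is universal with these properties. Indeed, any other such vertex algebra is a $U$-module whose vacuum vector is killed by $\g$, and the resulting map intertwines the generating fields.

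The terms of the weight filtration are ideals, so $V_R$ is an inverse limit of vertex algebras. All $\lambda$-brackets below are polynomial in $\lambda$ modulo any given weight. The centre of $V_R$ is the space of vectors killed by $\g$. The quotient $J=V_R/\hbar V_R$ is a Poisson vertex algebra with $\{\cdot{}_\lambda\cdot\}=\hbar^{-1}[\cdot{}_\lambda\cdot]$. It contains $R[[e]]$ by $e_i\mapsto e_{i,0}$, and there $\{f_\lambda g\}=\{f,g\}$.

Suppose that the family is regular, with Darboux coordinates $(y,c)$. Then $J$ is the completed polynomial ring over $R$ in the $\partial^my^i$ and $\partial^mc^j$. Let $J_c$ be the closed $R$-subalgebra generated by the $\partial^mc^j$.

\begin{prop}
\label{chiraldarboux}
The $y^i$ have lifts $Y^i\in V_R$ with $[Y^i{}_\lambda Y^j]=\hbar\eps^{ij}$. The commutant of the $Y^i$ reduces modulo $\hbar$ onto $J_c$.
\end{prop}

\begin{proof}
Let $y_i$ be the linear combinations of the $y^j$ with $\{y^j,y_i\}=\delta_i^j$. Then $\{y^i{}_\lambda f\}=\sum_m\lambda^m\,\partial f/\partial(\partial^my_i)$. Suppose that we have lifts with
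\[
[Y^i{}_\lambda Y^j]\equiv\hbar\eps^{ij}+\hbar^{l+1}b^{ij}(\lambda)\pmod{\hbar^{l+2}},
\]
where $l\geq1$ and $b^{ij}(\lambda)=\sum_mb^{ij}_m\lambda^m$ with $b^{ij}_m\in J$. Skew symmetry gives $b^{jk}(\mu)=-b^{kj}(-\mu-\partial)$, and the Jacobi identity gives
\[
\{y^i{}_\lambda b^{jk}(\mu)\}-\{y^j{}_\mu b^{ik}(\lambda)\}=\{b^{ij}(\lambda)_{\lambda+\mu}y^k\}.
\]
We use the usual homotopy for the variational complex, cf.~\cite{BDK}. Let $E$ be the Euler derivation counting the degree in the $\partial^my_i$. In the last identity replace each power $\lambda^m$ by $\partial^my_i$ and sum over $i$. With $a^j=\sum_{i,m}(\partial^my_i)b^{ij}_m$, the Leibniz rules and skew symmetry turn the result into
\[
\{y^j{}_\mu a^k\}+\{a^j{}_\mu y^k\}=(E+2)\,b^{jk}(\mu).
\]
The identities satisfied by $b$ are homogeneous for $E$, so we may apply this to $(E+2)^{-1}b$. Subtracting from $Y^j$ a lift of the corresponding $a^j$ multiplied by $\hbar^l$ then removes the error term. In the limit we obtain the required lifts.

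The operators $\hbar^{-1}Y^i_{(m)}/m!$, $m\geq0$, commute with each other and reduce modulo $\hbar$ to $\partial/\partial(\partial^my_i)$. So the commutant reduces into $J_c$. Suppose that these operators send a vector $v$ into $\hbar^lV_R$, where $l\geq 1$. The leading coefficients of its images form a closed $1$-form in the variables $\partial^my_i$, with finitely many terms in each degree. By the Poincar\'e lemma we can change $v$ by a multiple of $\hbar^l$ so that the images lie in $\hbar^{l+1}V_R$. Starting from any lift of an element of $J_c$, we obtain a lift in the commutant.
\end{proof}

\begin{thm}
\label{centre}
Let $K\supset\K$ be a differential field and $(\g,\omega)$ a regular affine family over $K$. Then the centre of $V_K$ reduces modulo $\hbar$ onto $J_c$.
\end{thm}

\begin{proof}
We move the origin to the generic point. Let $\Lambda$ be the localization of $K[\xi_1,\dotsc,\xi_n]$ at $\xi=0$, with $\partial\xi_i=0$, and regard $\xi$ as the linear form $e_i\mapsto\xi_i$. The family $(\g,\omega+\xi([\;,\,]))$ over $\Lambda$ is regular, of the same rank $2d$. Choose Darboux coordinates $(y,c)$ for it. By Proposition \ref{chiraldarboux} we have lifts $Y^i\in V_\Lambda$, and lifts $C^j\in V_\Lambda$ of the $c^j$ in their commutant.

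Let $k$ be the algebraic closure of the fraction field of $\Lambda$. The derivations $\partial$ and $\partial/\partial\xi_i$ extend uniquely to commuting derivations of $k$. We have $V_\Lambda\subset V_k$. We claim that the family over $k[[z]]$ which defines $V_k$ has a moving polarization.

Proposition \ref{balanced} and Lie's theorem give a balanced solvable subalgebra of $\g\otimes_Kk$ of codimension $d$, isotropic for $\omega+\xi([\;,\,])$, and an adapted basis in which it acts triangularly. Taylor expansion
\[
\exp\Bigl(z\partial+\sum_i\zeta_i\,\partial/\partial\xi_i\Bigr)\colon k\to k[[z,\zeta_1,\dotsc,\zeta_n]],
\]
followed by the substitution $\zeta_i=s(e_i)$, is a ring homomorphism $k\to B$. It equals $e^{z\partial}$ on $K$ and sends $\xi$ to $\xi+s$. Extension of scalars along it turns our subalgebra into a moving polarization, as claimed.

By Proposition \ref{freefield}, every element of $J_c$ has a central lift in $V_k$. Given an element of the commutant of the $Y^i$, we subtract a central element with the same reduction, divide by $\hbar$, and repeat. This shows that the commutant is the centre. So the $C^j$ are central in $V_k$, and hence in $V_\Lambda$. Setting $\xi=0$ gives central elements of $V_K$. Their reductions and the derivatives of these generate $J_c$ topologically over $K$. Conversely, a central element reduces into $J_c$ by Proposition \ref{chiraldarboux}.
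\end{proof}

\section{Quantization of a class of compatible brackets}
\label{section3}

\subsection{Operators at a point of the line}

We now let the vertex algebra of the punctured disc act on the vacuum module at its centre.

\begin{prop}
\label{operators}
Let $(\g,\omega)$ be an affine family over $\K[[z]]$, with vacuum module $V$. Let $w$ be coordinates over $\K((z))$ in which the brackets $\pi^{ij}=\{w^i,w^j\}$ lie in $\K((z))$. Then there are $\K[[\hbar]]$-linear operators $W^i(f)$ on $V$, depending $\K$-linearly on $f\in\K((z))$, with the following properties.
\begin{enumerate}
\item $[W^i(f),W^j(g)]=\hbar\Res(\pi^{ij}fg)$.
\item $W^i(f)$ raises the weight, and modulo $\hbar$ it is multiplication by $\Res fw^i(z)$.
\item $W^i(f)$ commutes with every filtration preserving $U$-endomorphism of $V$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $K=\K((z))$ with $\partial=\partial_z$. The family is regular over $K$, and a $K$-linear change turns $w$ into Darboux coordinates $(y,c)$. Lift the $y^i$ by Proposition \ref{chiraldarboux}, lift the $c^j$ to central elements by Theorem \ref{centre}, and undo the linear change. We obtain lifts $W^i\in V_K$ of the $w^i$ with $[W^i{}_\lambda W^j]=\hbar\pi^{ij}$.

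On $V/V_{\geq m}$ the fields $\sum_{l\in\Z}e_{i,l}z^l$ and the scalar fields $\phi(z)$, $\phi\in K$, are mutually local. Such a set of fields generates a vertex algebra, with translation operator $\partial_z$ \cite{Li}. By \eqref{relations} the generators satisfy \eqref{ope}. The universal property therefore assigns a field on $V/V_{\geq m}$ to each uncompleted vector of $V_K$.

The field of a monomial is a normally ordered product of derivatives of generating fields. So a vector of weight at least $l$ gives a field whose coefficients raise the weight by at least $l$. Hence the assignment extends to $V_K$, compatibly for all $m$. Modulo $\hbar$ the generating fields act by multiplication by $e_i(z)$, and so the field $W^i(z)$ acts by multiplication by $w^i(z)$. The operators $W^i(f)=\Res fW^i(z)$ have the three properties.
\end{proof}

Consider a regular pencil whose local family at $\infty$ is affine, with structure constants $c_{ij}^k(z)$ and $\omega_{ij}(z)$. Let $A$ be the $\K[\hbar]$-algebra with generators $\mathsf e_i$ and relations
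\begin{equation}
\label{envelope}
\mathsf e_i\mathsf e_j-\mathsf e_j\mathsf e_i=\hbar\sum_kc_{ij}^k(0)\,\mathsf e_k+\hbar\,\omega_{ij}(0),
\end{equation}
completed by weight. It is a deformation quantization of $(\K[[x]],\br_\circ)$, which we call the \emph{enveloping quantization} for the chosen affine coordinates. If $\infty$ is nondegenerate and we use Darboux coordinates, it is the Moyal algebra.

\begin{prop}
\label{infinity}
Let $V_\infty$ be the vacuum module of the affine family $-z\br^\infty$. Then $A$ acts on $V_\infty$ by $U$-endomorphisms. The generator $\mathsf e_i$ raises the weight, and modulo $\hbar$ it acts as multiplication by $e_{i,0}$.
\end{prop}

\begin{proof}
The structure constants and the cocycle of this family are divisible by $z$. So $\ad a$ has no pole for $a\in z^{-1}\g$, and $\kappa$ vanishes on $z^{-1}\g$. Moreover $[\g,z^{-1}\g]\subset\g$ and $\Res\omega(\g,z^{-1}\g)=0$. Hence right multiplication by $e_{i,0}$ preserves $U\g$. By \eqref{relations}, modulo $\g$ the $e_{i,0}$ satisfy \eqref{envelope} with the opposite sign on the right-hand side. The right multiplications therefore satisfy \eqref{envelope}.
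\end{proof}

\subsection{Proof of quantizability}

\begin{thm}
\label{main}
Let $\br_\bullet+t\br_\circ$ be a regular pencil on $\K[[x]]$. Suppose that the local family at each finite degenerate point is of Lie type, and that the local family at $\infty$ is affine. Then the enveloping quantization $A$ of $\br_\circ$ has a commutative subalgebra whose reduction modulo $\hbar$ is the Magri algebra $\Mcal$.
\end{thm}

\begin{proof}
Choose a finite set $T\subset\Pone$ containing $\infty$ and so large that the pencil is regular over the ring $R$ of functions on $\Pone\setminus T$. Let $w=(y,c)$ be Darboux coordinates over $R$, and put $\Omega=R\,dt$.

\emph{Step 1: commuting operators.} Let $a\in T$ be finite. The local family at $a$ is of Lie type, whether or not $a$ is degenerate. Let $V_a$ be the vacuum module of an affine family as in Definition \ref{lietype}. Apply Proposition \ref{operators} to the coordinates $(\tilde w,u)$ of Proposition \ref{extend}. This gives operators $W_a^i(f)$ and $U_a^l(f)$ on $V_a$.

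At $\infty$ we take the module $V_\infty$ of Proposition \ref{infinity}. Since $-z\br^\infty=-z^2\br_t$, Proposition \ref{operators} applies to the coordinates $w$, with $\pi^{ij}=-z^2\eps^{ij}$. It gives operators $W^i_\infty(f)$.

For $\alpha\in\Omega$ write $W^i_a(\alpha)=W_a^i(\alpha/dz)$, where $z$ is the local parameter at $a$. At $\infty$ we have $dt=-z^{-2}dz$. So at every $a\in T$ we have the same formula
\[
[W_a^i(\phi\,dt),W_a^j(\psi\,dt)]=\hbar\,\eps^{ij}\operatorname{res}_a(\phi\psi\,dt).
\]
Let $M$ be the tensor product over $\K[[\hbar]]$ of the $V_a$, $a\in T$, completed by weight. By the residue theorem the operators $W^i(\alpha):=\sum_{a\in T}W^i_a(\alpha)$ on $M$ commute with each other. The operators $U^l_a(z^{-m-1})$, $m\geq0$, commute with them. They also commute with each other, because $\{u^l,u^{l'}\}$ is constant.

Let $\{P_b\}$ be the collection consisting of the $U^l_a(z^{-m-1})$ and of the $W^i(\alpha)$, with $\alpha$ running through a basis of $\Omega$. These operators commute with each other and with the action of $A$ on the factor $V_\infty$.

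\emph{Step 2: coinvariants.} The ring $M/\hbar M$ is the completed polynomial ring in the coefficients $x^i_{a,m}$ and $u^l_{a,m}$ of the arcs at the points $a\in T$. Modulo $\hbar$ the operator $P_b$ is multiplication by an element $p_b$ without constant term. We claim that the linear parts of the $p_b$ and of the $e_{i,0}$ at $\infty$ form a basis of the space of linear forms.

The operators $U^l_a(z^{-m-1})$ give exactly the $u^l_{a,m}$, so we may work modulo these. The linear part of $w$ is a matrix in $GL_n(R)$. Hence the linear parts coming from the $W^i(\alpha)$ can be replaced, by an invertible change, with the forms
\[
\sum_{a\in T}\operatorname{res}_a\bigl(x^i_a(z)\,\alpha\bigr).
\]
Such a form depends only on $i$ and the principal parts of $\alpha$. A rational differential on $\Pone$ is determined by its principal parts, and the only condition on these is that the residues sum to zero. So these forms are independent, and the $x^i_{\infty,0}$ complete them to a basis. The linear parts of the $e_{i,0}$ span the same space as the $x^i_{\infty,0}$. This proves the claim.

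Give the $P_b$ weight one, and consider the map
\[
\K[P_b]\mathbin{\widehat\otimes}A\to M,\qquad Q\otimes\mathsf a\mapsto Q\,\mathsf a\cdot1 .
\]
The associated graded modules of both sides are free over $\K[\hbar]$. By the claim, the map between them is an isomorphism modulo $\hbar$. Therefore our map is an isomorphism of filtered modules. Setting all $P_b$ to zero, we obtain an $A$-linear surjection
\[
\Pi\colon M\to A,\qquad\Pi(1)=1,
\]
whose kernel is the closure of $\sum_bP_bM$.

Modulo $\hbar$, the map $\Pi$ is the continuous ring homomorphism which kills the $p_b$ and sends $e_{i,0}$ to $e_i|_{z=0}\in\K[[x]]$. Restriction to constant arcs, that is $x^i_a(z)\mapsto x^i$ and $u^l_a(z)\mapsto0$, has the same values on these generators, because $\sum_{a\in T}\operatorname{res}_a(w^i\alpha)=0$. So $\Pi$ reduces to restriction to constant arcs.

\emph{Step 3: the Hamiltonians.} Let $Z$ be one of the operators $W^j_\infty(f)$, where $j>2d$ and $f\in\K((z))$. As $w^j$ is a Casimir, Proposition \ref{operators} shows that these operators commute with each other, with all $P_b$ and with $A$. So $Z$ induces an endomorphism of the left $A$-module $A$. This endomorphism is right multiplication by $H_Z:=\Pi(Z\cdot1)$, and it follows that the elements $H_Z$ commute with each other.

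By Step 2, $H_Z$ reduces modulo $\hbar$ to $\Res(fw^j)\in\K[[x]]$. These are the generators of $\Mcal$ found in Proposition \ref{generators}. The closed $\K[[\hbar]]$-subalgebra generated by the $H_Z$ is commutative. Since $A$ is an inverse limit of finite dimensional algebras, the reduction of this subalgebra is closed, and so it equals $\Mcal$.
\end{proof}

Any member of the pencil can be moved to $\infty$ by a change of basis. This multiplies the local families by units, and it affects neither $\Mcal$ nor the properties of being affine or of Lie type. We obtain the following consequences.

\begin{cor}
Consider any two compatible Lie brackets on a finite dimensional space $\g$, i.e.~any finite dimensional $\Lie^2$-algebra. Let $\mu\in\g^*$ be a point at which some member of the pencil attains the largest rank occurring in the pencil. Then for every member, the Magri algebra at $\mu$ is quantizable in the enveloping algebra $U_\hbar(\g)$ of that member, completed at $\mu$.
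\end{cor}

\begin{proof}
All local families are affine in the coordinates $e_i-\mu(e_i)$.
\end{proof}

\begin{cor}
Consider a regular pencil of rank $2d$ in $n$ variables, not necessarily linear. Suppose that the isotropy Lie algebra of each degenerate member is reductive of rank $n-2d$. Then the Magri algebra is quantizable in an enveloping quantization of every member of the pencil.
\end{cor}

\begin{proof}
All local families are affine by Propositions \ref{darboux} and \ref{reductive}.
\end{proof}

When $\br_\circ$ is symplectic there are no nonconstant Casimirs. Magri's Hamiltonians are then the traces of the powers of the recursion operator $N=\pi_\bullet\pi_\circ^{-1}$, where $\pi_\bullet$ and $\pi_\circ$ are the two Poisson tensors.

\begin{cor}
Suppose that $\br_\circ$ is symplectic and that the local families at the degenerate points are of Lie type. Then the functions $\tr N^m$, $m\geq1$, are simultaneously quantizable in the Moyal algebra of $\br_\circ$.
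\end{cor}

\begin{proof}
Take coordinates $x$ in which $\pi_\circ$ is constant. Adjoin a variable $v$, and let $\{f,v\}_t$ be the divergence of the vector field $\{f,\cdot\}_t$ with respect to $dx$. This is a pencil, since the modular vector field is Poisson and depends linearly on the bracket. The variable $v$ is a Casimir of $\br_\circ$.

Let $\Pf$ be the Pfaffian of $\pi_\bullet+t\pi_\circ$. Hamiltonian vector fields preserve $dx/\Pf$, so $v-\log(\Pf/\Pf|_{x=0})$ is a Casimir over $\K(t)$. The extended pencil is thus regular of corank one. The square of $\Pf$ is proportional to $\det(t+N)$. Expanding at $t=\infty$, we see that the Magri algebra contains all $\tr N^m$.

The extended pencil has no new degenerate points, and we check that it is again of Lie type at each of them. Take an affine family with coordinates $(x,u)$ as in Definition \ref{lietype}, and adjoin $v$ in the same way, using the volume form $dx\,du$. Then $\{u^l,v\}=0$, and setting $u=0$ gives our extended local family. The matrix of brackets of the variables $(x,v)$ has odd size and contains an invertible block of size one less, so the extended family is regular over $\K((z))$. If $e$ are the affine coordinates and $de=g\,dx\,du$, then $v'=v+\log(g/g|_{x=u=0})$ satisfies $\{e_i,v'\}=\tr\ad e_i\in\K[[z]]$. So the extended family is affine.

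At $\infty$ we choose Darboux coordinates over $\K[[z]]$ which reduce to $(x,v)$ at $z=0$. Theorem \ref{main} gives commuting lifts in the Moyal algebra with an additional central variable $v$, and we set $v=0$.
\end{proof}

\begin{rem}
Theorem \ref{main} is a formal statement. It does not assert that the lifts are polynomial, and it says nothing about points at which all members of the pencil drop rank. Nor have we decided whether the condition of Lie type can be omitted, but without it the problem is no longer specific to compatible brackets. Indeed, let $f_1,\dotsc,f_m$ be any commuting functions on a formal symplectic disc. Adjoin variables $c_j$ which are Casimirs of the symplectic bracket $\br_\circ$. Let $\{x^i,c_j\}_\bullet=\{x^i,f_j\}_\circ$, and let the other $\bullet$-brackets of coordinates be zero. This is a regular pencil with Casimirs $c_j-f_j/t$, cf.~\cite{IMM}. So the theorem with no condition on the degenerate members would imply that every involutive family is quantizable.
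\end{rem}

\end{document}
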